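\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\del}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\tH}{\widetilde H}
\newcommand{\ttau}{\tilde\tau}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Var}{Var}

\title{Non-Orientable Triangulations of Large Genus and the Constant $p_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the generating series for locally orientable triangulations satisfies a Riccati equation, whose scaling limit is the
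equation proved by Carrell for the map asymptotics constant $p_g$. From it we obtain an explicit asymptotic formula for the number of rooted
triangulations of a non-orientable surface whose genus tends to infinity, uniformly over all possible numbers of faces. We also prove the
corresponding formula for orientable surfaces. In addition we determine the Stokes constant in the asymptotic expansion of $p_g$,
which proves the second conjecture of Garoufalidis and Mari\~no.
\end{abstract}

\maketitle

\section{Introduction}

A map is a cellular embedding of a connected graph, possibly with loops and multiple edges, in a closed surface. It is rooted if an oriented
corner is distinguished, and it is a triangulation if every face has degree three. A surface of Euler characteristic $2-2g$ has type $g$, so
$g$ may be a half-integer for a non-orientable surface. The term locally orientable covers both kinds of surface.

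Bender and Canfield~\cite{BC86} proved that, for fixed $g$, the numbers of rooted maps with $n$ edges on the orientable and the non-orientable
surface of type $g$ are asymptotic to $t_gn^{5(g-1)/2}12^n$ and $p_gn^{5(g-1)/2}12^n$. Gao~\cite{G91,G93} found the same constants $t_g$ and $p_g$
in the enumeration of triangulations and of many other classes. They are described by the formal solutions
\[ u(z)=z^{1/2}\sum_{k\ge0}u_kz^{-5k/2},\qquad v(z)=z^{1/4}\sum_{k\ge0}v_kz^{-5k/4},\qquad u_0=1,\quad v_0=-\sqrt3, \]
of the equations
\begin{equation}\label{uv}
u^2-\tfrac16u''=z,\qquad 2v'-v^2+3u=0.
\end{equation}
Starting from a recurrence of Goulden and Jackson~\cite{GJ08}, it was shown in \cite{BGR08,GLM08} that $u_g=-2^{g-2}\Gamma(\frac{5g-1}2)t_g$.
The growth of $t_g$ then follows from Kapaev's work on the Painlev\'e~I equation~\cite{K04}.

Garoufalidis and Mari\~no~\cite{GM10} gave an asymptotic expansion of $v_k$ to all orders, up to an undetermined Stokes constant $S'$. Its leading term is
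$\frac{S'}{2\pi i}\big(\frac5{4\sqrt3}\big)^k\Gamma(k)$. They made two conjectures. The first,
\begin{equation}\label{Carrell}
v_k=2^{\frac{k-3}2}\,\Gamma\Big(\frac{5k-1}4\Big)\,p_{\frac{k+1}2},
\end{equation}
is the main theorem of Carrell~\cite{C14}. The second, supported in \cite{GM10} by numerical evidence and a physical argument, is the value of $S'$.
Our first result proves it.

\begin{thm}\label{Stokes}
We have $S'=i\sqrt6$. That is, $v_k\sim\frac{\sqrt6}{2\pi}\big(\frac5{4\sqrt3}\big)^k\Gamma(k)$, and
\[ p_g\sim\frac{24\sqrt2}{5\pi}\Big(\frac{25}{96}\Big)^g\,\frac{\Gamma(2g-1)}{\Gamma\big(\frac{5g-3}2\big)}\qquad\mbox{as }g\to\infty. \]
\end{thm}

In Theorem~\ref{Stokes} the size of the map tends to infinity before the type does. One would like to remove this restriction.
Let $\tau(n,g)$ and $\ttau(n,g)$ be the numbers of rooted triangulations with $2n$ faces of the orientable and the non-orientable surface of type $g$.
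These triangulations have
\[ V=n+2-2g \]
vertices. Budzinski and Louf~\cite{BL21} determined $\tau(n,g)$ up to a factor $e^{o(n)}$. An extended abstract of Gao and Kang~\cite{GK20} states an
asymptotic equivalent for $\tau(n,g)$ when $g$ and $V$ both tend to infinity. More recently Elvey Price, Fang, Louf and Wallner~\cite{EFLW25} treated
one-face maps in all regimes, and posed an equivalent for $\tau(n,g)$ with $g/n\to\theta\in(0,\frac12)$ as their Conjecture~27.
For $\ttau(n,g)$ there are recurrences, due to Carrell~\cite{C14} and to Bonzom, Chapuy and Do{\l}\k{e}ga~\cite{BCD22}, but we know of no earlier
asymptotic formula in which $g$ grows with $n$.

To state the main theorem, define for $\phi>0$
\begin{equation}\label{param}
X=\coth\phi,\quad G=\sqrt{3X^2-2},\quad t=\frac{X(X^2-1)}{4G^3},\quad \xi=\frac{\sinh2\phi}6+\frac{2\tanh\phi}3-\phi.
\end{equation}
Since $d\xi/d\phi=\frac23\sinh^2\phi\tanh^2\phi$, the ratio $\xi/\phi$ increases from $0$ to $\infty$ and has positive derivative.
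Given $h,V>0$, we define $\phi$, $\nu$ and $\sigma>0$ by
\begin{equation}\label{saddle}
\frac\xi\phi=\frac hV,\qquad \nu=\frac h{2\xi}=\frac V{2\phi},\qquad \sigma^2=V\Big(1+\frac Vh\Big)-\nu XG^2.
\end{equation}
The last expression is positive by \eqref{cumulants} below. Let $\Gamma^*(y)=\Gamma(y)/(\sqrt{2\pi}\,y^{y-1/2}e^{-y})$, which tends to $1$ as $y\to\infty$, and put
\[ \Omega=\frac{\Gamma(h)\,\xi^{-h}\,t^{-n-1}}{\sigma\,\Gamma^*(\nu)\,\Gamma^*(V)}. \]

\begin{thm}\label{Main}
As $g\to\infty$, uniformly for all $n\ge2g-1$,
\begin{align}
\ttau(n,g)&\sim\frac{e^{-\phi}}{4\pi^{3/2}\,G}\;\Omega, &&\mbox{where }h=2g-1,\label{mainN}\\
\tau(n,g)&\sim\frac{4^{-g}\,G}{12\pi^2\,n\sqrt{X\nu}}\;\Omega, &&\mbox{where }h=2g.\label{mainO}
\end{align}
\end{thm}

There are no triangulations with $n<2g-1$, and bounded $g$ is covered by \cite{G91}. Thus both numbers are now known asymptotically in every regime.
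When $g$ is proportional to $n$, the limit of $t$ is the parameter $\la$ of \cite{BL21}. We do not prove a uniform formula for other classes of maps.

The paper is arranged as follows. In Section~2 we show that the Riccati equation in \eqref{uv} has an exact counterpart for triangulations.
Section~3 treats $V=O(\log n)$, up to an unknown periodic function. In Section~4 we express the series of fixed type through polynomials in $X$
and estimate these polynomials uniformly in the type. In Section~5 we extract coefficients when $V$ is at least of order $\log n$, up to a second unknown
function, which has a limit at infinity. The two functions agree where the ranges overlap, so both are constant, and the theorems follow.

\section{Matrix Integrals and a Riccati Equation for Triangulations}

For $n\ge1$ let
\[ T_n(N)=\sum_g\tau(n,g)N^{n+2-2g},\qquad L_n(N)=T_n(N)+\sum_g\ttau(n,g)N^{n+2-2g}, \]
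and let $T(x,N)=\sum_{n\ge1}T_n(N)x^n$ and $L(x,N)=\sum_{n\ge1}L_n(N)x^n$. For positive integers $N$ we have the identities of formal series \cite{BIZ80,GJ97}
\begin{equation}\label{matrix}
\sum_n\frac{T_n(N)}{6n}x^n=\log\big\langle e^{\sqrt x\,\Tr M^3/3}\big\rangle_{\mathbb C},\qquad
\sum_n\frac{L_n(N)}{12n}x^n=\log\big\langle e^{\sqrt x\,\Tr M^3/6}\big\rangle_{\mathbb R}.
\end{equation}
The first average is over $N\times N$ Hermitian matrices with density proportional to $e^{-\Tr M^2/2}$. The second is over real symmetric matrices with
density proportional to $e^{-\Tr M^2/4}$.

Put $x=(4s)^{-3/2}$, let a prime denote $\del/\del s$ in this section, and define
\begin{gather*}
H_N=N\sqrt s-\frac{N^2+T(x,N)}{4s},\qquad \tH_N=N\sqrt s-\frac{N(N+1)+L(x,N)}{4s},\\
R_N=H_N',\qquad y_N=\tH_N-H_{N-1}.
\end{gather*}

\begin{thm}\label{Equations}
With $N$ an indeterminate,
\begin{align}
2y_N'+y_N^2&=s-3R_{N-1},\label{Ric}\\
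R_N&=(H_N-\tH_N)(\tH_{N+2}-H_N),\label{Back}\\
2R_NR_N''-(R_N')^2&=4sR_N^2-8R_N^3-N^2,\label{P34}\\
R_N'&=R_N(H_{N+1}-2H_N+H_{N-1}).\label{Toda}
\end{align}
\end{thm}

Equations \eqref{P34} and \eqref{Toda} are classical. For the other two we write a skew form in a basis of ordinary orthogonal polynomials, an idea of
Br\'ezin and Neuberger~\cite{BN91}, and we use the duality between the orthogonal and symplectic ensembles~\cite{MW03}.

\begin{proof}
Every coefficient is a polynomial in $N$, so it suffices to take $N=-2m$ with $m\ge2$ an integer. For a polynomial $f(\la)$ let
$I(f)=-i\int f(\la)e^{-\la^3/3+s\la}d\la$, taken along any vertical line in the left half-plane. Then $I(f)'=I(\la f)$ and $I(\del_\la f)=I((\la^2-s)f)$.
Let $(f,g)=I(f\del_\la g-g\del_\la f)$ and
\[ \Delta_k=\det\big[I(\la^{i+j})\big]_{0\le i,j<k},\qquad \Pi_m=\Pf\big[(\la^i,\la^j)\big]_{0\le i,j<2m}. \]
By the formulas of Heine and de Bruijn (see \cite{M04}), these are constant multiples of the $k$-fold integral of $\prod_{i<j}(\la_i-\la_j)^2$ and the
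$m$-fold integral of $\prod_{i<j}(\la_i-\la_j)^4$. Substituting $\la=-\sqrt s+i(4s)^{-1/4}\mu$ gives, up to constant factors,
\[ \Delta_k=e^{-\frac23ks^{3/2}}s^{-\frac{k^2}4}\,\bbE_{2,1}\,e^{i\sqrt x\,p_3/3},\qquad
\Pi_m=e^{-\frac23ms^{3/2}}s^{-\frac{m(2m-1)}4}\,\bbE_{4,1}\,e^{i\sqrt x\,p_3/3}. \]
Here $p_j=\sum_i\mu_i^j$, and $\bbE_{\be,c}$ is the average with weight $e^{-cp_2/2}\prod_{i<j}|\mu_i-\mu_j|^\be$, in $k$ and $m$ variables respectively.
Expanding in powers of $x$ gives asymptotic expansions as $s\to\infty$ in a sector about the positive axis, and these may be differentiated.

Integration by parts gives, for a polynomial $F$ in $p_1,p_2,\dots$ and $l\ge0$,
\[ c\,\bbE_{\be,c}[p_{l+1}F]=\bbE_{\be,c}\Big[\frac\be2\sum_{a+b=l-1}p_ap_bF+\Big(1-\frac\be2\Big)l\,p_{l-1}F+\sum_{j\ge1}j\,p_{j+l-1}\frac{\del F}{\del p_j}\Big]. \]
This determines all moments as polynomials in $p_0$. Written in the variables $-2i^jp_j$, the recursion for $(\be,c)=(4,1)$ is the recursion for $(1,\frac12)$
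with $p_0=-2m$. Also $T(-x,k)=T(x,-k)$. Identifying functions with their expansions, we obtain from \eqref{matrix}
\[ \Delta_k'/\Delta_k=H_{-k},\qquad 2\Pi_m'/\Pi_m=\tH_{-2m}. \]

For large $s$ let $\pi_j$ be the monic orthogonal polynomials for $I$, with $\eta_j=I(\pi_j^2)=\Delta_{j+1}/\Delta_j$ and
$\la\pi_j=\pi_{j+1}+b_j\pi_j+r_j\pi_{j-1}$. Differentiating the orthogonality relations in $s$ gives the usual Toda relations
\[ b_j=\eta_j'/\eta_j=H_{-j-1}-H_{-j},\qquad b_j'=r_{j+1}-r_j,\qquad r_j=\eta_j/\eta_{j-1}=R_{-j}, \]
and \eqref{Toda} follows. Evaluating $I$ on $\del_\la(\pi_j^2)$ and $\del_\la(\pi_j\pi_{j-1})$ gives
\[ r_{j+1}+r_j+b_j^2=s,\qquad r_j(b_j+b_{j-1})=j. \]
Hence $2r_jb_j=j+r_j'$ and $b_j'+b_j^2+2r_j=s$. Eliminating $b_j$ gives \eqref{P34}.

For $i<j$ we have $(\pi_i,\pi_j)=I(\del_\la(\pi_i\pi_j))=I(\la^2\pi_i\pi_j)$. This equals $\eta_j(b_j+b_{j-1})$ if $j-i=1$, equals $\eta_j$ if $j-i=2$,
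and vanishes otherwise. Since $\Pi_m=\Pf[(\pi_i,\pi_j)]_{0\le i,j<2m}$, expansion along the last column gives
\begin{equation}\label{Pf1}
\Pi_m=\eta_{2m-1}(b_{2m-1}+b_{2m-2})\Pi_{m-1}-\eta_{2m-1}\eta_{2m-2}\Pi_{m-2}.
\end{equation}
For fixed $f,g$ we have $2(f,g)'=(\la f,g)+(f,\la g)$. Thus $2\Pi_m'$ is the sum over $j<2m$ of the pfaffians in which $\pi_j$ is replaced by $\la\pi_j$.
As the pfaffian is alternating and multilinear in the polynomials,
\[ 2\Pi_m'=(b_0+\dots+b_{2m-1})\Pi_m+\eta_{2m}\Pi_{m-1}. \]
So $c_m=\eta_{2m}\Pi_{m-1}/\Pi_m$ equals $\tH_N-H_N$. Now \eqref{Pf1} reads
\[ r_{2m}/c_m=b_{2m-1}+b_{2m-2}-c_{m-1}=H_N-\tH_{N+2}, \]
which is \eqref{Back}. Moreover
\[ 2c_m'=c_m(2b_{2m}+\tH_{N+2}-\tH_N)=2b_{2m}c_m-c_m^2-r_{2m}. \]
Since $y_N=c_m-b_{2m}$, we find $2y_N'+y_N^2=b_{2m}^2+r_{2m}-2r_{2m+1}=s-3r_{2m+1}$, which is \eqref{Ric}.
\end{proof}

Let $D=x\,\del/\del x$ and
\begin{align*}
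f(x,N)&=\sum_{n\ge-1}f_nx^n=\frac N{2x}+(3D+2)(N^2+T(x,N)),\\
K&=\sum_{n\ge0}K_nx^n=3N-1+L(x,N)-T(x,N-1).
\end{align*}

\begin{cor}
The following equations hold.
\begin{align}
K&=2+4x(3D+2)K+xK^2+6xf(x,N-1),\label{RicK}\\
2xf(x,N)&=\big(N+L(x,N)-T(x,N)\big)\notag\\
&\qquad\times\big(1-x(5N+6+L(x,N+2)-T(x,N))\big),\label{BackK}\\
6(D+1)f(x,N)&=f(x,N)\big(T(x,N+1)-2T(x,N)+T(x,N-1)\big).\label{TodaK}
\end{align}
\end{cor}
\begin{proof}
Substitute $y_N=\sqrt s(1-2xK)$ and $R_N=8sx^2f(x,N)$ in \eqref{Ric}, \eqref{Back} and \eqref{Toda}.
\end{proof}

We will also use the Goulden--Jackson recurrence~\cite{GJ08},
\begin{equation}\label{GJ}
(n+1)T_n=4n(3n-2)f_{n-2}+4\sum_{i+j=n-2,\ i,j\ge-1}f_if_j\qquad(n\ge1).
\end{equation}
For example, \eqref{GJ} and \eqref{RicK} give $L_1=4N^3+9N^2+7N$ and $L_2=32N^4+118N^3+202N^2+128N$, in agreement with \cite{BCD22}.

\section{Triangulations with Few Vertices}

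From now on $C$ and $c$ denote positive constants which may change from line to line. Let $a_n(\nu)=T_n(\nu)/(6^n(n-1)!)$, where in this section $\nu$ is a complex variable.
In the orientable and the non-orientable case respectively, put
\[ \Psi_n(\nu)=\pi\big(a_n(\nu)+a_{n-1}(\nu)\big),\qquad \Psi_n(\nu)=\sqrt{\frac\pi6}\;\frac{L_n(2\nu)}{12^n\,\Gamma(n+\frac12)}. \]

\begin{pro}\label{Few}
In each case there is a continuous function $\varpi$ of period $1$, which takes the value $1$ at some point, with the following property.
If $n\to\infty$, $1\le V=O(\log n)$ and $\varrho=V/\log n$, then
\[ [\nu^V]\Psi_n=(\varpi(\varrho)+o(1))\,\frac{6^\varrho}{\Gamma(\varrho)}\,\frac{(\log n)^V}{V!}. \]
\end{pro}
\begin{proof}
All estimates are uniform for $\nu$ in a bounded set. The logarithms in \eqref{matrix} have nonnegative coefficients, so they are dominated coefficientwise by the averages themselves.
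We have $(\Tr M^3)^2\le(\Tr M^2)^3$, and $\Tr M^2$ has a gamma distribution. This gives $T_n(N)=O(6^nn!\,n^C)$ and $L_n(N)=O(12^nn!\,n^C)$ for each positive integer $N$,
and by positivity for bounded complex $N$. So $a_n$ and $k_n=K_n(2\nu)/(12^n\Gamma(n+\frac12))$ grow at most polynomially. We estimate convolutions by
\begin{equation}\label{conv}
\sum_{i_0\le i\le n/2}(i+1)^C\,i!\,(n-i)!=O\big((n-i_0)!\big).
\end{equation}
Apply the polynomial bound to the factor of smaller index in \eqref{GJ} and \eqref{RicK}. This gives
\begin{align*}
a_n&=a_{n-2}+\frac{2\nu}na_{n-1}+O\Big(n^{-2}\big(1+\max_{j<n}|a_j|\big)\Big),\\
k_n&=\Big(1+\frac\nu n\Big)k_{n-1}+O\Big(n^{-2}\big(1+\max_{j<n}|k_j|\big)\Big).
\end{align*}
Hence $1+\max_{j\le n}j^{-|\nu|}|a_j|$ grows by a factor at most $1+O(n^{-2})$ at each step, and likewise for $k_j$. So $a_n$ and $k_n$ are $O(n^{|\nu|})$.

Let $e_n=\pi(a_n+(1-\nu/n)a_{n-1})$ or $e_n=\sqrt{\pi/6}\,k_n$, according to the case. Then
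\[ \Psi_n=e_n+O(n^{|\nu|-1}),\qquad e_n=(1+\nu/n)e_{n-1}+O(n^{|\nu|-2}). \]
With $\theta=|\nu|-\operatorname{Re}\nu$, consecutive terms of $e_nn^{-\nu}$ therefore differ by $O(n^{\theta-2})$. This sequence has a holomorphic limit $\chi(\nu)$
on the region $\theta<\frac34$, which contains $[0,\infty)$, and
\begin{equation}\label{fixedN}
\Psi_n=\chi(\nu)n^\nu+O(n^{|\nu|-1})\quad(\theta\le\tfrac12),\qquad \Psi_n=O(n^{|\nu|-1/2})\quad(\theta\ge\tfrac12).
\end{equation}

Let $\nu\ge0$. Extracting coefficients in \eqref{TodaK} and \eqref{BackK} and using \eqref{conv}, we get
\begin{align*}
\nu\,a_n(\nu+1)&=6n\,a_{n-1}(\nu)+O(n^\nu),\\
L_n(2\nu)&=2\nu L_{n-1}(2\nu+2)+O\big(12^n\Gamma(n+\tfrac12)n^{\nu-1}\big).
\end{align*}
In both cases it follows that $\nu\chi(\nu+1)=6\chi(\nu)$. So $\chi(0)=0$, and $\varpi(\nu)=6^{-\nu}\Gamma(\nu)\chi(\nu)$ has period $1$.

For $N=1$, the coefficients of $x^n$ in the two averages in \eqref{matrix} are $72^{-n}$ and $36^{-n}$ times
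$(6n)!/((3n)!\,(2n)!)\sim432^n(n-1)!/(2\pi)$. By \eqref{conv}, applied to the identity $DZ=Z\,D\log Z$, taking the logarithm does not change these asymptotics.
Thus $T_n(1)\sim\frac3\pi6^nn!$ and $L_n(1)\sim\frac6\pi12^nn!$. This gives $\varpi(1)=1$ in the orientable case and $\varpi(\frac12)=1$ in the other.

We finish by Selberg's method~\cite{S54}. On the circle $\nu=\varrho e^{i\psi}$, $|\psi|\le\pi$, the estimates \eqref{fixedN} give
\[ \Psi_n=\nu n^\nu\big(\chi(\varrho)/\varrho+O(\varrho|\psi|)\big)+O(n^{\varrho-1/2}). \]
In Cauchy's formula the main term contributes $\chi(\varrho)(\log n)^V/V!$. Since $|n^\nu|=e^{V\cos\psi}$, the errors contribute
$O\big(\varrho^{-V}e^V(\varrho^2/V+n^{-1/2})\big)=o\big(\varrho(\log n)^V/V!\big)$. As $1/\Gamma(\varrho)\asymp\varrho$, this is the claim.
\end{proof}

\section{A Structure Theorem}

Put $t=xN$ and $\hbar=1/N$, so that $D=t\,\del/\del t$. Let $X=1+2t+\cdots$ and $G=1+6t+\cdots$ be the power series defined by \eqref{param}, and let
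\[ Y=X-1,\quad q=X(X^2-1),\quad \delta=\tfrac32q^2\frac d{dX},\quad \al=\frac{\delta X}X,\quad \la=-\tfrac12q(3X^2-1). \]
Differentiating \eqref{param}, with $N$ fixed, gives
\begin{equation}\label{ops}
\begin{gathered}
D=\tfrac12qG^2\frac d{dX},\qquad \delta=12tG\,D=-\frac d{d\xi},\qquad \frac\del{\del s}=-\hbar\frac{\sqrt s}G\,\delta,\\
\delta\log\frac{\sqrt s}G=\la,\qquad \delta\log\frac{s(X^2-1)}{G^2}=q,\qquad \delta\phi=-\tfrac32Xq.
\end{gathered}
\end{equation}
Also $N=2q(\sqrt s/G)^3$. Both $DY$ and $D\log G=\frac32Xq$ are polynomials in $Y$ with nonnegative coefficients. It follows that the coefficients of $t,t^2,\dots$ in $Y$ and $G$ are positive.

Define power series $A,J,W$ in $t$ and $\hbar$ by
\begin{gather*}
R_N=\frac s{G^2}(X^2-1)(1+X^2A),\qquad R_{N-1}=\frac s{G^2}(X^2-1+X^2J),\\ y_N=\frac{\sqrt s}G(1-2W).
\end{gather*}
Write $A_h,J_h,W_h$ for their coefficients of $\hbar^h$. By \eqref{ops}, equations \eqref{P34} and \eqref{Ric} become
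\begin{align}
8A&=(12X^2-16)X^2A^2+8(X^2-1)X^4A^3\notag\\
&\quad+\hbar^2\Big[(6X^2-1)(X^2-1)^2(1+X^2A)^2\label{eqA}\\
&\qquad\qquad+2(1+X^2A)(\delta+\al)(\delta+2\al)A-X^2\big((\delta+2\al)A\big)^2\Big],\notag\\
W&=\hbar(\delta+\la)W+W^2-\tfrac12\hbar\la+\tfrac34X^2J.\label{eqW}
\end{align}
Since $A_0$ vanishes at $t=0$, equation \eqref{eqA} forces $A_0=0$. Also $A_h=0$ for odd $h$.

At fixed $s$ we have $\del_N(\hbar^hX^2G^{-2}F(t))=\hbar^{h+1}X^2G^{-2}\nabla_hF$, where
\[ \nabla_h=D-h-2(X^2-1), \]
and $\del_N((X^2-1)G^{-2})=\hbar X^2G^{-2}(X^2-1)$. Taylor's formula in $N$ gives $J_0=0$ and, for $h\ge1$,
\begin{equation}\label{eqJ}
J_h=\frac{(-1)^h}{h!}\nabla_{h-1}\cdots\nabla_1(X^2-1)+\sum_{k=2}^h\frac{(-1)^{h-k}}{(h-k)!}\nabla_{h-1}\cdots\nabla_k\big((X^2-1)A_k\big).
\end{equation}
Now \eqref{eqW} gives $W_0=0$ and $W_1=\frac14q(3X^2-3X-1)$. For $h\ge2$ put $B_h=W_h/X^2$. Then, for $h\ge3$,
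\begin{equation}\label{eqB}
B_h=\big(\delta+2\al-\tfrac32Xq\big)B_{h-1}+\sum_{i=2}^{h-2}X^2B_iB_{h-i}+\tfrac34J_h.
\end{equation}
The numbers of triangulations are recovered from $R_N=8sx^2f$ and $L_n=K_n+T_n(N-1)$. For $g\ge2$,
\begin{align}
\tau(n,g)&=\frac1{2(3n+2)}[t^{n+1}]\,GXA_{2g},\label{coefO}\\
\ttau(n,g)&=[t^{n+1}]\frac{X^2}GB_{2g-1}+\frac1{8(3n+2)}[t^{n+2}]\frac{X^2}{G^2}\big(J_{2g}-(X^2-1)A_{2g}\big).\label{coefN}
\end{align}

We treat the two cases together, using the following notation and $F_0=F_1=0$.
\[
\begin{array}{l|cccccc}
 & F_h & d & \kappa & \be & \ga & \mu\\ \hline
\mbox{orientable} & 2^hA_h & 2 & 4 & \frac32\al & X^{-3/2} & \frac12\\[2pt]
\mbox{non-orientable} & B_h & 1 & 2 & 2\al-\frac32Xq & X^{-2}e^{-\phi} & 0
\end{array}
\]
Let $\cL=\delta+\be=\ga\,\delta\,\ga^{-1}$. Let $\cP_h^\kappa$ be the span of $Y^h,\dots,Y^{5h-\kappa}$, and write $\preceq$ for coefficientwise inequality of polynomials in $Y$. Put
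\[ P=\delta Y/Y=\tfrac32Y(1+Y)^2(2+Y)^2. \]
Then $0\preceq\al=PY/(1+Y)\preceq P$ and $0\preceq\frac32Xq=P/(2+Y)\preceq\frac12P$. So in both cases
\begin{equation}\label{Lmono}
(j-\tfrac12)PY^j\preceq\cL Y^j\preceq(j+2)PY^j\qquad(j\ge1).
\end{equation}
Hence $\rho_h=\cL^{h-1}(YX^{4-\kappa})$ lies in $\cP_h^\kappa$, and its coefficients of $Y^h,\dots,Y^{5h-\kappa}$ are all positive. We give $\cP_h^\kappa$ the norm
\[ \|F\|_h=\min\{a\ge0:\ -a\rho_h\preceq F\preceq a\rho_h\}. \]

\begin{pro}\label{Norms}
\begin{enumerate}
\item[(a)] The map $\cL:\cP_h^\kappa\to\cP_{h+1}^\kappa$ has norm $1$. Multiplication by a fixed element of $\cP_i^0$ maps $\cP_h^\kappa$ to $\cP_{h+i}^\kappa$ with norm $O(h^{-i})$.
\item[(b)] Fix a polynomial $Q$ of degree at most $\kappa$. If $i,j\ge2$, $i+j=h$, $E\in\cP_i^\kappa$ and $F\in\cP_j^\kappa$, then
\[ \|QEF\|_h\le C\epsilon_{i,h}\|E\|_i\|F\|_j,\qquad \epsilon_{i,h}=\min\Big\{h^{-2},\tbinom{h-2}{i-1}^{-1}\Big\}. \]
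\item[(c)] The map $\nabla_h:\cP_h^\kappa\to\cP_{h+1}^\kappa$ has norm $O(\log(h+1))$.
\end{enumerate}
\end{pro}
\begin{proof}
By \eqref{Lmono}, $\cL$ preserves $\preceq$ and $P\rho_h\preceq\frac2h\rho_{h+1}$. Every element of $\cP_i^0$ is dominated by a multiple of $P^i$. This proves (a).

For (b) we may take $Q=X^\kappa$, $E=\rho_i$ and $F=\rho_j$. We have
\[ \cL(X^\kappa\rho_i\rho_j)=X^\kappa(\rho_{i+1}\rho_j+\rho_i\rho_{j+1})+(\kappa\al-\be)X^\kappa\rho_i\rho_j, \]
and $\kappa\al-\be\succeq0$ in both cases. By induction $\binom{h-2}{i-1}X^\kappa\rho_i\rho_j\preceq\cL^{h-2}(X^\kappa\rho_1^2)\preceq C\rho_h$.
This suffices if $i,j\ge3$. If $i$ or $j$ is $2$, the bound $Ch^{-2}$ comes from (a).

For (c), note that $D-h$ maps $\cP_h^\kappa$ to $\cP_{h+1}^\kappa$ and preserves $\preceq$. So by (a) it is enough to bound $\|(D-h)\rho_h\|_{h+1}$. From $\delta=12tGD$ we get
\[ (D-h-1)\cL=\cL(D-h)+\tfrac32Xq\,\delta+(D\be-\be), \]
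where the last term is multiplication by an element of $\cP_2^0$. By (a),
$\|(D-h-1)\rho_{h+1}\|_{h+2}\le\|(D-h)\rho_h\|_{h+1}+C/h$, and (c) follows.
\end{proof}

\begin{thm}\label{Structure}
In both cases $F_h\in\cP_h^\kappa$ for $h\ge2$, and
\[ \|F_h-\cL^dF_{h-d}\|_h=O(h^{-2}). \]
In the non-orientable norm, $\|J_h\|_h$ and $\|(X^2-1)A_h\|_h$ are $O(2^{-h}h^C)$.
\end{thm}
\begin{proof}
That $A_h\in\cP_h^4$ and $J_h,B_h\in\cP_h^2$ follows by induction from \eqref{eqA}--\eqref{eqB}. For $B_2$, note that $\delta W_1$, $\la W_1$ and $W_1^2$ are divisible by $q^2$.
Let $E_h=F_h-\cL^dF_{h-d}$ and $c_h=\max\{1,\|F_2\|_2,\dots,\|F_h\|_h\}$, so that $c_h\le c_{h-1}+\|E_h\|_h$.

We begin with the orientable case. The linear terms on the right of \eqref{eqA} are $2\hbar^2(\cL^2+Q)A$ for some $Q\in\cP_2^0$. Each quadratic term is a polynomial of degree at most $4$
times two series whose $i$th coefficients vanish for $i<2$ and, by Proposition~\ref{Norms}(a), have norm $O(2^{-i}c_i)$. In the cubic term we first multiply the two factors of
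smallest index. Proposition~\ref{Norms} then gives, for $h\ge3$,
\begin{equation}\label{boot}
\|E_h\|_h\le\frac{Cc_{h-1}}{h^2}+C\sum_{2\le m\le\min(2h/3,\,h-2)}\epsilon_{m,h}\Big(c_m+\sum_{i=2}^{m-2}c_ic_{m-i}\Big)c_{h-m}.
\end{equation}
In particular $\sum c_hw^h$ is dominated by the solution $y(w)$, $y(0)=0$, of an equation $y=C(w^2+wy+y^2+y^3)$. That solution is analytic at $0$, so $b_*=\limsup c_h^{1/h}$ is finite.

The bracket in \eqref{boot} is $O((b_*+1)^m)$. Choose $\theta>0$ so small that, for large $h$, the terms $(b_*+1)^m/\binom{h-2}{m-1}$ decrease by a factor of at least $2$ at each step
while $m\le\theta h$. Then the terms with $m\le\theta h$ contribute $O(h^{-2}c_{h-1})$. For the other terms $\epsilon_{m,h}=O(e^{-ah})$, where $a>0$ depends only on $\theta$.
So for every $b>b_*$,
\[ \|E_h\|_h\le Ch^{-2}c_{h-1}+O\big((be^{-a})^h\big),\qquad\mbox{and hence}\qquad c_h=O\Big(\sum_{k=0}^h(be^{-a})^k\Big). \]
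Thus $b_*\le\max\{1,b_*e^{-a}\}$, which forces $b_*=1$. Taking $1<b<e^a$ shows that $c_h$ is bounded and that $\|E_h\|_h=O(h^{-2})$.

We turn to the non-orientable case, writing $\rho_h^{\rm o}$ for the orientable $\rho_h$. We have
$X^2\rho_{h+1}^{\rm o}=(\delta-\frac12\al)(X^2\rho_h^{\rm o})\preceq\delta(X^2\rho_h^{\rm o})$, while \eqref{Lmono} gives $\delta\rho_h\preceq\frac{h+1}h\rho_{h+1}$.
By induction $X^2\rho_h^{\rm o}\preceq h\rho_h$, so $\|(X^2-1)A_h\|_h=O(h2^{-h})$. By \eqref{eqJ} and Proposition~\ref{Norms}(c),
\[ \|J_h\|_h\le Ch\sum_{j=0}^h2^{j-h}\frac{(C\log h)^j}{j!}=O(2^{-h}h^{2C+1}). \]
So \eqref{eqB} also implies \eqref{boot}, and the same argument applies.
\end{proof}

\section{Asymptotic Behaviour}

By Theorem~\ref{Structure}, $F_h$ is close to $\cL^{h-k}F_k$ for a large fixed $k$. Since $\cL$ is conjugate to $-d/d\xi$, we study its powers by a Laplace transform in $\xi$.

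\begin{pro}\label{Laplace}
Let $\Phi=(X-1)^aX^b(X+1)^{b'}$ with $a>0$ and $b,b'\ge0$, and let $m=(a+b+b')/5$. Then $\Phi=\int_0^\infty\varphi(N)e^{-N\xi}dN$ for $\xi>0$, where $\varphi$ is continuous and strictly
positive, $\varphi(N)=O(N^{a-1})$ as $N\to0$, and
\[ \lim_{N\to\infty}N^{1-m}\varphi(N)=\frac1{\Gamma(m)}\lim_{\xi\to0}\xi^m\Phi>0. \]
\end{pro}
\begin{proof}
With $\omega=1/X$ we have
\[ \xi=\frac\omega{3(1-\omega^2)}+\frac{2\omega}3-\operatorname{artanh}\omega,\qquad \frac{d\xi}{d\omega}=\frac{2\omega^4}{3(1-\omega^2)^2}. \]
On the closed first quadrant this function has no critical point other than $0$, and it tends to $\infty$ exactly at $1$ and at $\infty$. It is real on $(0,1)$, has imaginary part $-\pi/2$
on $(1,\infty)$, and maps the positive imaginary axis bijectively to itself.

Lift a ray $\arg\xi=\theta\in(0,\pi)$, starting with $\omega\sim(15\xi/2)^{1/5}$. The lift cannot meet the real axis or escape to infinity at finite $\xi$.
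It could meet the imaginary axis only if $\theta=\pi/2$, and it would then coincide with that axis, although it starts at the angle $\pi/10$.
So the whole ray lifts to the quadrant. By reflection, $\omega(\xi)$ is analytic for $|\arg\xi|<\pi$ and omits $0$ and $\pm1$. As $\xi\to\infty$ it can accumulate only at $1$ or $\infty$.
By connectedness it tends to $1$, and then $|1-\omega|\asymp1/|\xi|$.

Thus $\Phi$ is analytic for $|\arg\xi|<\pi$, is $O(|\xi|^{-a})$ at $\infty$, and is asymptotic to $(15\xi/2)^{-m}$ at $0$. Its inverse Laplace transform is
\[ \varphi(N)=\frac1{2\pi iN}\int e^\zeta\,\Phi(\zeta/N)\,d\zeta, \]
taken along the rays $\arg\zeta=\pm3\pi/4$, $|\zeta|\ge1$, joined by the arc of the unit circle through $1$. This function is real analytic. The bound at $0$ is immediate, and the limit at $\infty$
follows from dominated convergence and Hankel's formula.

Since $\delta\Phi/\Phi$ is a polynomial in $Y$ with nonnegative coefficients, $\delta^k\Phi\ge0$ for all $k$. So $\Phi$ is completely monotone in $\xi$, and $\varphi\ge0$ by Bernstein's theorem.
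All of this applies also to $\Phi^{1/2}$. Hence $\varphi$ is the convolution square of a nonnegative function with isolated zeros, and $\varphi>0$.
\end{proof}

Since $e^{2\phi}=(X+1)/(X-1)$, Proposition~\ref{Laplace} applies to $Y^iX^l/\ga$ for $i\ge1$ and $l\ge0$. For $F\in\cP_k^\kappa$ we may therefore define $\widehat F$ by
\[ F=\ga\int_0^\infty\widehat F(N)\,N^{k-1-\mu}e^{-N\xi}\,dN. \]
The function $\widehat F$ is continuous on $(0,\infty]$ and is $O(N^{-1/2})$ at $0$. Moreover
\begin{equation}\label{hat}
\widehat{\cL F}=\widehat F,\qquad |\widehat F|\le\|F\|_k\,\widehat{\rho_1}.
\end{equation}

Let $t_c=1/(12\sqrt3)$. The series $r=X/G$ satisfies $r(1-r^2)=8t$ and $r(0)=1$, and $X^2=2r^2/(3r^2-1)$. So the only singularity of $r$, $1/r$ and $X$ in $|t|\le t_c$ is $t_c$.
There $r$ and $1/r$ have square-root singularities, and $X\sim c(1-t/t_c)^{-1/4}$. By singularity analysis~\cite{FS09}, the series $r$ and $1/r$ converge absolutely at $t_c$, and
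$[t^l]Y\asymp t_c^{-l}l^{-3/4}$ for $l\ge1$.

The next proof passes from real zeros to a local limit theorem, in the manner of Harper~\cite{H67} and Bender~\cite{B73}. Outside of coefficient extractions,
$t,X,\xi,\dots$ now take the values given by \eqref{saddle}.

\begin{pro}\label{Transfer}
Fix $F\in\cP_k^\kappa$, an integer $j\ge0$, and a power series $w(t)$ converging absolutely at $t_c$. Let $h\to\infty$ with $\nu$ bounded away from $0$, and let $m=h+V+O(1)$. Then
\[ [t^m]\,wX^j\cL^{h-k}F=\big(w(t)\widehat F(2\nu)+o(1)\big)X^j\Theta,\qquad \Theta=\frac{\ga\,\Gamma(h)\,\xi^{-h}t^{-m}}{(2\nu)^\mu\sqrt{2\pi}\,\sigma}. \]
\end{pro}
\begin{proof}
By linearity we may take $F=Y^iX^{5k-\kappa-i}$ with $k\le i\le5k-\kappa$. Then $\widehat F>0$ on $(0,\infty]$. Let $Q=X^j\cL^{h-k}F$. The gamma distribution with large shape parameter
concentrates at its mean, so
\begin{equation}\label{real}
Q=X^j\ga\int_0^\infty\widehat F(N)N^{h-1-\mu}e^{-N\xi}dN\sim X^j\ga\,\widehat F(h/\xi)\,(h/\xi)^{-\mu}\,\Gamma(h)\,\xi^{-h},
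\end{equation}
uniformly for $h/\xi$ bounded away from $0$. Let $Z$ be the random variable with $\bbP(Z=l)=t^l\,([t^l]Q)/Q(t)$.
From \eqref{ops} we get $-D\xi=1/(12tG)=\xi+\phi$ and $D\phi=-\frac12XG^2$. Hence
\begin{equation}\label{cumulants}
D\log\xi^{-h}=h\Big(1+\frac\phi\xi\Big)=h+V,\qquad D^2\log\xi^{-h}=hD\frac\phi\xi=\sigma^2.
\end{equation}
Put $\eta=1-t/t_c$. The function $D(\phi/\xi)$ is continuous and positive on $(0,t_c)$. It is asymptotic to $\phi/\xi\sim6t\log(1/t)$ at $0$ and to $\frac54\eta^{-2}$ at $t_c$.
So $\sigma^2\asymp V$ if $t\le t_c/2$, and $\sigma^2\asymp h/\eta^2$ otherwise. Since $V=2\nu\phi=h\phi/\xi\to\infty$, we have $\sigma\eta\to\infty$ in either case.

For fixed real $\zeta$, replacing $t$ by $te^{\zeta/\sigma}$ therefore changes each of $X$, $\ga$, $\xi$ and $D(\phi/\xi)$ by a factor $1+o(1)$. By \eqref{real}, \eqref{cumulants} and Taylor's formula,
\[ \bbE\,e^{\zeta(Z-h-V)/\sigma}\to e^{\zeta^2/2}. \]
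So $(Z-h-V)/\sigma$ is asymptotically standard normal and $\Var Z\sim\sigma^2$.

Next we bound the characteristic function of $Z$. Suppose that $\Phi$ is a positive multiple of $\prod(X-x_i)^{m_i}$ with $x_i\in[-1,1]$ and $m_i>0$.
The zeros of $\sum m_i/(X-x_i)$ lie between the $x_i$, so $\delta\Phi$ has the same form. Starting from $\Phi=F/\ga$, we see that the polynomial $Q$ is a positive multiple of
$\prod(Y+y_i)$ with all $y_i\ge0$, and at least $h$ of the $y_i$ are $0$. Correspondingly $Z$ is a sum of independent variables $Z_i$.
If $P_l=\bbP(Z_i=l)$ and $|\psi|\le\pi$, then
\begin{equation}\label{char}
1-|\bbE\,e^{i\psi Z_i}|^2=\sum_{l,l'}P_lP_{l'}\big(1-\cos((l-l')\psi)\big).
\end{equation}

Suppose that $t\le t_c/2$, and let $p=Y/(Y+y_i)$. Then $P_0=1-p$, $P_1\asymp p$, $P_2\asymp pt$, and
\[ \Var Z_i\le C(p(1-p)+pt)\le C(P_0P_1+P_1P_2). \]
So \eqref{char} is at least $c\psi^2\Var Z_i$, and $|\bbE\,e^{i\psi Z}|\le e^{-c\sigma^2\psi^2}$.

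Suppose that $t>t_c/2$, and consider a factor with $y_i=0$. Then $P_l\ge c\eta$ for $1\le l\le2/\eta$, so \eqref{char} is at least $c\min\{1,\psi^2/\eta^2\}$.
Also $|Y(te^{i\psi})|/Y(t)\le C(\eta/|\psi|)^{1/4}$. Together these give $|\bbE\,e^{i\psi Z_i}|\le(1+c\psi^2/\eta^2)^{-1/8}$, and so
$|\bbE\,e^{i\psi Z}|\le(1+c\sigma^2\psi^2/h)^{-h/8}$.

In both cases $|\bbE\,e^{i\psi Z}|\le(1+c\sigma^2\psi^2)^{-1}$ for large $h$. Fourier inversion and dominated convergence show that $\sqrt{2\pi}\,\sigma\,\bbP(Z=m-l)$ is bounded uniformly in $l$
and tends to $1$ for each fixed $l$. Multiply by $t^l[t^l]w$, sum over $l$, and apply \eqref{real}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $\mathcal R$ be the ratio of the left side to the right side in \eqref{mainN} or \eqref{mainO}. We must show that $\mathcal R\to1$ along every sequence with $g\to\infty$.
In the orientable case $h$ and $k$ below are even.

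First suppose that $\nu$ is bounded away from $0$. By Theorem~\ref{Structure} and Proposition~\ref{Norms}(a),
\[ \|F_h-\cL^{h-k}F_k\|_h\le C/k\qquad(h\ge k\ge2). \]
By \eqref{hat}, $\widehat{F_k}$ converges to a continuous function $S$ on $(0,\infty]$, uniformly away from $0$.
Apply Proposition~\ref{Transfer} to $F_k$. To bound the difference, apply it also to $\rho_1$, with the coefficients of $w$ replaced by their absolute values. Letting $k\to\infty$ gives
\[ [t^{n+1}]\,wX^jF_h=\big(w(t)S(2\nu)+o(1)\big)X^j\Theta, \]
where $m=n+1$ in $\Theta$. We use this in \eqref{coefO} with $GX=r^{-1}X^2$, and in the first term of \eqref{coefN} with $X^2/G=rX$.

For the second term of \eqref{coefN}, let $w$ be obtained from $r^2$ by taking absolute values of coefficients. By \eqref{Lmono}, $\rho_{h+1}\preceq3\delta\rho_h=36tGD\rho_h$.
By Theorem~\ref{Structure} the term is therefore $O(2^{-h}h^C[t^{n+1}]\,wG\rho_h)$, which is $o(X\Theta)$ by Proposition~\ref{Transfer}. We conclude that
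\begin{equation}\label{large}
\mathcal R=\Sigma(\nu)+o(1),\qquad
\Sigma(\nu)=\Gamma^*(\nu)S(2\nu)\cdot\begin{cases}\pi^{3/2}&\mbox{(orientable)},\\ 2\sqrt2\,\pi&\mbox{(non-orientable)}.\end{cases}
\end{equation}
The function $\Sigma$ is continuous on $(0,\infty]$.

Next suppose that $\nu$ is bounded above. Then $\xi=h/(2\nu)\to\infty$ and $e^{2\phi}\sim12\xi$. From $\xi/\phi\le h$ we get $\phi=O(\log h)$.
So $V=O(\log h)$, $h\sim n$ and $\nu\ge c/\log n$. It follows that
\[ 2\phi=\log\frac{6n}\nu+o(1),\qquad \frac V{\log n}\sim\nu,\qquad (2\phi)^V\sim\Big(\frac6\nu\Big)^\nu(\log n)^V. \]
Also $\sigma^2\sim V$ and $\Gamma(h)h^V\sim\Gamma(h+V)$. Since $1/(12t)=G(\xi+\phi)=\xi+\phi+\frac12+o(1)$, we have $(12t\xi)^{-h-V}\sim e^{V+\nu}$. Using $\xi=h\phi/V$, these estimates combine to give
\[ \frac{\Gamma(h)\,\xi^{-h}t^{-h-V}}{\sigma\,\Gamma^*(\nu)\,\Gamma^*(V)}\sim\frac{2\pi}{\sqrt\nu}\,12^{h+V}2^{-V}\,\Gamma(h+V)\,\Lambda,\qquad
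\Lambda=\frac{6^\nu}{\Gamma(\nu)}\frac{(\log n)^V}{V!}. \]
Now $X,G\to1$, $e^{-\phi}\sim\sqrt{\nu/(6n)}$ and $t\sim\nu/(6n)$. In \eqref{mainN} we have $h+V=n+1$, and in \eqref{mainO} we have $h+V=n+2$. So their right sides are asymptotic to
\[ \sqrt{6/\pi}\;12^n\,\Gamma(n+\tfrac12)\,2^{-V}\Lambda\qquad\mbox{and}\qquad \pi^{-1}6^n(n-1)!\,\Lambda. \]
Compare this with Proposition~\ref{Few}. In the orientable case $a_{n-1}$ does not contribute to $[\nu^V]\Psi_n$, by parity. In the non-orientable case the orientable triangulations counted by $L_n$
make an exponentially small contribution. Hence
\begin{equation}\label{small}
\mathcal R=\varpi(\nu)+o(1).
\end{equation}

For any $\nu_0>0$, the choice $V=\lfloor\nu_0\log h\rfloor$ gives $\nu\to\nu_0$, and then both \eqref{large} and \eqref{small} apply. So $\Sigma=\varpi$ on $(0,\infty)$.
This function is periodic, has a limit at infinity, and takes the value $1$. It is therefore identically $1$.
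Every sequence with $g\to\infty$ has a subsequence to which \eqref{large} or \eqref{small} applies, so $\mathcal R\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Stokes}]
The polynomials $X^4A_h$, $X^2J_h$ and $W_h$ have degree at most $5h$ in $X$. Let $\bar A$ and $\bar W$ be the sums of the terms $\hbar^hX^{5h}$ in $X^4A$ and in $W$.
Since $\nabla_h$ raises degrees by at most $4$, the corresponding part of $X^2J$ is again $\bar A$, by \eqref{eqJ}.

Put $\hbar X^5=z^{-5/4}/(6\sqrt3)$. On terms of top degree, $\hbar\delta$ acts as $-3^{-1/2}z^{-1/4}\,d/dz$, while $\hbar\al$ and $-\hbar\la$ both become $z^{-5/4}/(4\sqrt3)$.
With these replacements, the parts of top degree in \eqref{eqA} and \eqref{eqW} are
\begin{gather*}
8\bar A=12\bar A^2+6\hbar^2X^{10}+2\hbar^2(\delta-3\al)(\delta-2\al)\bar A,\\
(1-2\bar W)^2-2\hbar(\delta+\la)(1-2\bar W)=1-3\bar A.
\end{gather*}
These are the equations \eqref{uv} for $u=z^{1/2}(1-3\bar A)$ and $v=-\sqrt3\,z^{1/4}(1-2\bar W)$. Since $\xi\sim\frac2{15}X^{-5}$ as $X\to\infty$, Proposition~\ref{Laplace} gives, for $h\ge2$,
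\[ v_h=2\sqrt3\Big(\frac5{4\sqrt3}\Big)^h\lim_{\xi\to0}\xi^hW_h=2\sqrt3\Big(\frac5{4\sqrt3}\Big)^h\Gamma(h)\,\widehat{B_h}(\infty). \]
We showed above that $\Sigma(\infty)=1$, so $\widehat{B_h}(\infty)\to S(\infty)=1/(2\sqrt2\,\pi)$. Hence $v_h\sim\frac{\sqrt6}{2\pi}\big(\frac5{4\sqrt3}\big)^h\Gamma(h)$.
The formula for $p_g$ follows from \eqref{Carrell} with $k=2g-1$.
\end{proof}

\end{document}
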